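# Exponential lower bounds in positive characteristic: depth three, depth four, and width two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove exponential lower bounds for unrestricted depth-three and depth-four arithmetic circuits over every field of fixed positive characteristic, including $\overline{\mathbb F}_p$. Over infinite fields, the previous bounds were quasipolynomial. Our bounds also hold for border complexity, and for our explicit polynomials they are optimal up to the constant in the exponent. We then settle the question left open by Bringmann, Ikenmeyer and Zuiddam: in characteristic 2, $\overline{\mathsf{VBP}_2}\ne\overline{\mathsf{VF}}$.

## 1. Introduction

### 1.1 Models

A *depth-four circuit* ($\Sigma\Pi\Sigma\Pi$) is an expression $\sum_{i=1}^s\prod_j g_{ij}$ with polynomials $g_{ij}$. Its *top fan-in* is $s$. Its *size* is $s$ plus the number of distinct nonconstant monomials in the $g_{ij}$, which is at most the usual gate count. It has *depth three* if all $g_{ij}$ are affine. We assume neither homogeneity nor any bound on the degree or the number of factors.

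A *width-two branching program of length $s$* is an expression $\mathbf u^TM_1\cdots M_s\mathbf v$, with constant vectors $\mathbf u,\mathbf v$ and $2\times2$ matrices $M_i$ of affine forms.

A circuit or program *approximates* $f\in\mathbb F[x]$ if it has constants in $\mathbb F((\epsilon))$ and computes $f+\epsilon g$ for some $g\in\mathbb F[[\epsilon]][x]$. Exact computation is a special case. The classes $\overline{\mathsf{VBP}_2}$ and $\overline{\mathsf{VF}}$ consist of the families approximated by polynomial-size width-two programs and formulas, respectively.

A *projection* replaces variables by variables or constants. It increases none of these complexities. We write $\mathrm{IMM}_{w,d}$ for the $(1,1)$ entry of a product of $d$ generic $w\times w$ matrices.

### 1.2 The problems and the best previous results

This account is from memory, since I could not search the literature. The proofs below do not depend on it.

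**Problem A. Prove exponential lower bounds for unrestricted depth-three or depth-four circuits over an infinite field.**

- Over a *fixed finite field*, exponential depth-three bounds are due to Grigoriev–Karpinski (1998) and Grigoriev–Razborov (2000). Over $\mathbb F_2$ itself, the Razborov–Smolensky method handles every constant depth. These arguments do not extend to $\overline{\mathbb F}_p$.
- For *homogeneous* depth-four circuits, Kayal–Limaye–Saha–Srinivasan and Kumar–Saraf (2014) proved bounds $N^{\Omega(\sqrt d)}$, for $N$ variables and degree $d$.
- For unrestricted constant-depth circuits, Limaye–Srinivasan–Tavenas (2021) proved superpolynomial bounds in zero or large characteristic. Bhargav–Dutta–Saxena (2022) and Amireddy–Garg–Kayal–Saha–Thankey (2023) refined the method, and Forbes (2024) extended the bounds to all fields. These bounds are all quasipolynomial.
- For border depth-three circuits of unbounded degree in positive characteristic, Orzel (2025) proved a linear bound on the top fan-in.

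**Problem B. Is $\overline{\mathsf{VBP}_2}=\overline{\mathsf{VF}}$ in characteristic 2?**

Bringmann–Ikenmeyer–Zuiddam (JACM 2018) proved equality in every other characteristic. Allender–Wang (2016) showed that some polynomials have no *exact* width-two program. Dutta–Ikenmeyer–Komarath–Mittal–Nanoti–Thakkar (STACS 2024) showed that in characteristic 2 every polynomial can be approximated in width two. Their programs have exponential length in general, and the question remained open.

### 1.3 New results

Define
$$G_{k,n,r}=\prod_{i=1}^k\ \sum_{a\in[n]^r}z_{i,a}\prod_{j=1}^r x_{i,j,a_j}.$$

**Theorem 1 (depth three).** Over any field of characteristic $p>0$, a depth-three circuit approximating $G_{k,n,2p}$ has top fan-in at least $(n/(2e))^{pk}$. Consequently, the required top fan-in is at least:

- (a) $2^{\Omega_p(N)}$ for the multilinear polynomial $G_{k,11,2p}$, where $N$ is its number of variables;
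- (b) $2^{\Omega_p(n)}$ for the $n\times n$ determinant and permanent;
- (c) $w^{\lfloor d/(2p+1)\rfloor/8}$ for $\mathrm{IMM}_{w,d}$, when $w\ge30^{2p}$.

**Theorem 2 (depth four).** For every power of two $D\ge512$ there is an explicit multilinear polynomial $\Phi_D$, with coefficients in $\{0,1\}$, degree $d=D(D+1)$ and $N\le3D^{12}$ variables, with the following property. Over any field of characteristic $p>0$, a depth-four circuit approximating $\Phi_D$ has size at least
$$D^{D/(2p)}=N^{\Omega(\sqrt d/p)}.$$
The same bound holds for $\mathrm{IMM}_{N,d+1}$.

**Theorem 3 (width two).** Over any field of characteristic 2, a width-two program approximating $W_k=1+x_0G_{k,11,8}$ has length at least $2^{k-2}$. Since $W_k$ has a formula of size $O(k)$, we have $\mathsf{VF}\not\subseteq\overline{\mathsf{VBP}_2}$.

Theorems 1 and 2 solve Problem A in every fixed positive characteristic. Theorem 3 answers Problem B negatively.

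### 1.4 The idea and its sources

The source paper is Dutta–Gesmundo–Ikenmeyer–Jindal–Lysikov, *Homogeneous Algebraic Complexity Theory and Algebraic Formulas*. Its key idea is to separate constants from computation. It splits each polynomial as $g(0)+\widehat g$, and it studies products of factors of the form "identity plus a constant-free part". These are Kumar's products $\prod(1+\ell_i)$ and their matrix versions $\prod(\mathrm{id}+A_i)$, which it manipulates through commutators of elementary matrices.

That paper uses this normal form for simulations over $\mathbb C$. We use it for lower bounds, by adding one observation. In characteristic $p$,
$$(1+\widehat g)^p\equiv1$$
modulo the $p$-th powers of the variables, and this congruence can be differentiated. For $2\times2$ matrices in characteristic 2, the same reduction turns the commutators of elementary matrices into scalars.

Several other tools are borrowed:

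- Our rank measure combines partial derivatives (Nisan–Wigderson), shifts (Kayal), multilinear projection (Kayal–Limaye–Saha–Srinivasan) and a skewed variable partition (Kayal–Nair–Saha).
- Dutta–Dwivedi–Saxena used logarithmic derivatives to study border circuits.
- Replacing variables by sums of copies, to withstand restrictions, appears in work of Kumar–Saptharishi.
- Fournier–Limaye–Mahajan–Srinivasan used inclusion matrices to study shifted partials of elementary symmetric polynomials.

## 2. The product lemma

For a field $K$ and a set of variables $Y$, let
$$R(Y)=K[Y]/(y^2:y\in Y).$$
This graded algebra has the multilinear monomials $y^T$, $T\subseteq Y$, as a basis. We write $\binom m{\le r}=\sum_{i\le r}\binom mi$.

Partition the variables as $X\sqcup Z$, with $|X|=m$. Let $\pi:K[X,Z]\to R(X)$ be the ring homomorphism that sets $Z$ to zero and reduces modulo squares. For $S\subseteq Z$, let $\partial_S=\prod_{z\in S}\partial_z$. Define
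$$\mu_{k,\ell}(f)=\dim\operatorname{span}\{x^T\pi(\partial_Sf):\ S\subseteq Z,\ |S|=k,\ T\subseteq X,\ |T|=\ell\}.$$

This is the rank of a matrix with rows $(S,T)$ and columns $U\subseteq X$. The entry is the coefficient of $z^Sx^{U\setminus T}$ in $f$ if $T\subseteq U$, and zero otherwise. Three properties follow.

- **(M1)** The measure is subadditive and invariant under nonzero scaling.
- **(M2)** It depends only on the multilinear monomials of $f$.
- **(M3)** If the coefficients of $f$ are polynomials or power series in a parameter, setting that parameter to zero does not increase the measure. Indeed, vanishing minors remain zero.

Call a polynomial *$t$-narrow* if each of its monomials contains at most $t$ distinct variables from $X$. Sums and derivatives of $t$-narrow polynomials are $t$-narrow. The product of a $t$-narrow and a $t'$-narrow polynomial is $(t+t')$-narrow.

**Lemma 4.** Let $\operatorname{char}K=p>0$, and let $P=\prod_jg_j$ be a product of any number of $t$-narrow polynomials. Then
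$$\mu_{k,\ell}(P)\le\binom m{\le \ell+ptk}.$$

*Proof.* By (M3), it suffices to prove the bound for $\prod_j(g_j+\tau)$ over $K(\tau)$. So we may assume that all constant terms are nonzero. After scaling, $g_j=1+\widehat g_j$ with $\widehat g_j(0)=0$.

Let $J=(v^p:v\in X\cup Z)$. Then $\pi(J)=0$. Every partial derivative maps $J$ into $J$, because $\partial(v^ph)=v^p\partial h$. Also,
$$g_j^p=1+\widehat g_j^{\,p}\equiv1\pmod J.$$
Hence, for $z\in Z$,
$$\partial_zP=\sum_j(\partial_zg_j)\prod_{i\ne j}g_i\equiv Pq_z\pmod J,
\qquad\text{where } q_z=\sum_jg_j^{p-1}\partial_zg_j.$$
The polynomial $q_z$ is $pt$-narrow, however many factors $P$ has.

We claim that $\partial_SP\equiv PQ_S\pmod J$ for some $pt|S|$-narrow polynomial $Q_S$. Take $Q_\emptyset=1$. Since congruences modulo $J$ can be differentiated, for $z\notin S$ we can take
$$Q_{S\cup\{z\}}=q_zQ_S+\partial_zQ_S.$$
This proves the claim.

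For $|S|=k$, the element $\pi(Q_S)$ has degree at most $ptk$, since only multilinear monomials in $X$ survive $\pi$. Thus every $x^T\pi(\partial_SP)$ with $|T|=\ell$ lies in the single space $\pi(P)\cdot R(X)_{\le\ell+ptk}$. Its dimension is at most $\binom m{\le\ell+ptk}$. ∎

Applying the lemma over $\mathbb F((\epsilon))$, followed by (M1) and (M3), gives the following.

**Corollary 5.** In characteristic $p$, if a sum of $s$ products of $t$-narrow polynomials approximates $f$, then for all $k,\ell$,
$$\mu_{k,\ell}(f)\le s\binom m{\le\ell+ptk}.$$

## 3. Depth three: proof of Theorem 1

Let $X$ and $Z$ be the $x$- and $z$-variables of $G_{k,n,r}$, so $m=krn$. Differentiating by one $z$-variable from each factor gives $n^{rk}$ distinct multilinear monomials in $X$. All other derivatives $\partial_S$ with $|S|=k$ vanish. Therefore
$$\mu_{k,0}(G_{k,n,r})=n^{rk}.\tag{1}$$

Take $r=2p$. Affine forms are 1-narrow. Corollary 5 and the standard bound $\binom m{\le q}\le(em/q)^q$ give
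$$n^{2pk}\le s\binom{2pkn}{\le pk}\le s(2en)^{pk}.$$
Hence $s\ge(n/(2e))^{pk}$.

**(a)** Since $11>4e$, taking $n=11$ gives $s\ge2^{pk}$. The number of variables is $N=k(11^{2p}+22p)$.

For the other two parts, write $G_{k,n,2p}$ as the sum of the weights of the source–sink paths in a layered graph. Each factor contributes $n^{2p}$ parallel paths of length $2p+1$, and the $k$ factors are joined in series.

**(b)** For $n=11$ the graph has $O_p(k)$ vertices. Following Valiant, identify the source with the sink and put a loop of weight 1 at every other vertex. Cycle covers now correspond to source–sink paths, which all have the same length. So the adjacency matrix has permanent $G_{k,11,2p}$ and determinant $\pm G_{k,11,2p}$. Padding with an identity block handles all larger matrix sizes.

**(c)** Put $n=\lfloor w^{1/(2p)}\rfloor\ge30$ and $k=\lfloor d/(2p+1)\rfloor$. The graph, padded with edges of weight 1, shows that $G_{k,n,2p}$ is a projection of $\mathrm{IMM}_{w,d}$. Since $n/(2e)\ge\sqrt n$ and $n\ge w^{1/(4p)}$, we obtain $s\ge w^{k/8}$. ∎

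## 4. Depth four: proof of Theorem 2

### 4.1 The polynomial

Let $D=2^L\ge512$, and put
$$b=2D^2+LD,\qquad n=D^8.$$
Note that $b+1\le3D^2$. Take disjoint sets $X_{i,a}$ of $b$ variables each, for $i\in[D]$ and $a\in[n]$. Their union $X$ has size $m\le3D^{11}$. With $e_D$ denoting the elementary symmetric polynomial of degree $D$, define
$$H_D=\prod_{i=1}^D\ \sum_{a=1}^n z_{i,a}\,e_D(X_{i,a}).$$

Obtain $\Phi_D$ from $H_D$ by replacing every $x\in X$ with a sum $y_{x,1}+\dots+y_{x,D}$ of fresh variables. It is multilinear of degree $D(D+1)$, has coefficients in $\{0,1\}$, and has $Dn(Db+1)\le3D^{12}$ variables.

We first show that the derivatives of $H_D$ generate a large ideal in $R(X)$. Corollary 5 then rules out small circuits with narrow factors. Finally, a random restriction removes the narrowness assumption.

### 4.2 The ideal of one elementary symmetric polynomial

The next lemma follows from Wilson's rank formula for inclusion matrices (1990). We include a direct proof.

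**Lemma 6.** Let $|Y|=b$, $1\le j\le u$ and $j+u\le b$. Over any field, multiplication by $e_{u-j}(Y)$ from $R(Y)_j$ to $R(Y)_u$ has rank at least
$$\binom bj-\binom b{j-1}\ \ge\ \frac1{b+1}\binom bj.$$

*Proof.* The transposed map sends $y^U$ to $\sum_{T\subseteq U,\,|T|=j}y^T$. Equivalently, it sends a multilinear form $v$ of degree $u$ to the degree-$j$ part of $v(y_1+1,\dots,y_b+1)$.

By the ballot theorem, there are $\binom bj-\binom b{j-1}$ sets $T=\{t_1<\dots<t_j\}\subseteq[b]$ with $t_i\ge2i$ for all $i$. For such a set, let $s_i$ be the $i$-th smallest element outside $T$. Then $s_i<t_i$. Since $j+u\le b$, we can choose a set $C$ of $u-j$ indices avoiding all $s_i$ and $t_i$.

The transposed map sends
$$y^C\prod_i(y_{t_i}-y_{s_i})\ \longmapsto\ \prod_i(y_{t_i}-y_{s_i}).$$
In the image, $y^T$ is the unique monomial with the largest sum of indices. So these images are linearly independent.

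Finally, $\binom bj-\binom b{j-1}=\binom bj\frac{b-2j+1}{b-j+1}$, and $2j\le b$. ∎

Put $\theta=D/(D+L)<1$. Define the *density* of a graded subspace $V\subseteq R(Y)$ by
$$\rho(V)=(1+\theta)^{-|Y|}\sum_i\theta^i\dim V_i.$$
Use the same formula for graded quotients. Then $\rho(R(Y))=1$ and $\rho(R(Y)/V)=1-\rho(V)$. Density is multiplicative under tensor products over disjoint variable sets.

**Lemma 7.** If $|Y|=b=2D^2+LD$, then the ideal generated by $e_D(Y)$ in $R(Y)$ has density at least $D^{-8}$.

*Proof.* Put $u=D^2$ and $j=D^2-D$, so that $\theta=u/(b-u)$. The ratio of $\binom bi\theta^i$ to the preceding term is $\theta(b-i+1)/i$, which is at least 1 exactly when $i\le u$. So the largest term occurs at $i=u$, and
$$\binom bu\theta^u\ge\frac{(1+\theta)^b}{b+1}.$$
Moreover,
$$\frac{\binom bu}{\binom bj}\le\Big(\frac{b-j}{j}\Big)^D=\Big(1+\frac{L+2}{D-1}\Big)^D\le e^{2L+4}\le55D^3.$$
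By Lemma 6, the degree-$u$ part of the ideal alone contributes density at least
$$\frac{\theta^u\binom bj}{(b+1)(1+\theta)^b}\ge\frac1{55D^3(b+1)^2}\ge\frac1{495D^7}\ge D^{-8}.\qquad∎$$

### 4.3 Circuits with narrow factors

**Lemma 8.** Let $t=\lfloor D/(2p)\rfloor$. In characteristic $p$, if a sum of $s$ products of $t$-narrow polynomials approximates $H_D$, then $s\ge D^{D/4}$.

*Proof.* Let $I^{(i)}$ be the ideal of $R(\bigcup_aX_{i,a})$ generated by the $n$ polynomials $e_D(X_{i,a})$. The quotient by this ideal is
$$\bigotimes_{a=1}^n R(X_{i,a})/(e_D(X_{i,a})).$$
By Lemma 7, $1-\rho(I^{(i)})\le(1-1/n)^n\le1/2$. Hence the ideal $I=\bigotimes_{i=1}^DI^{(i)}$ of $R(X)$ satisfies
$$\rho(I)\ge2^{-D}.\tag{2}$$

The ideal $I$ is generated by the products $\prod_ie_D(X_{i,a_i})$. These are homogeneous of degree $D^2$, and they are exactly the nonzero elements $\pi(\partial_SH_D)$ with $|S|=D$. Therefore
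$$\mu_{D,\ell}(H_D)=\dim I_{\ell+D^2}.$$

We have $ptD\le D^2/2$. Also, $\binom m{\le q}\le\theta^{-q}(1+\theta)^m$ because $\theta<1$. So Corollary 5 gives
$$\dim I_{\ell+D^2}\le s\,\theta^{-\ell-D^2/2}(1+\theta)^m.$$
Multiply by $\theta^{\ell+D^2}(1+\theta)^{-m}$ and sum over $0\le\ell\le m-D^2$. Together with (2), this gives
$$2^{-D}\le\rho(I)\le s\,m\,\theta^{D^2/2}.$$

Since $1+\xi\ge2^\xi$ for $\xi\in[0,1]$, we have $\theta^{-D}=(1+L/D)^D\ge2^L=D$. Thus
$$s\ge\frac{D^{D/2}}{2^D\cdot3D^{11}}\ge D^{D/4}.$$
The last step uses $D^{D/4}\ge4^D$ and $2^D\ge3D^{11}$, both valid for $D\ge512$. ∎

### 4.4 Arbitrary factors

Suppose a depth-four circuit of size less than $D^{D/(2p)}$ approximates $\Phi_D$. Independently for each $x\in X$, choose $h\in[D]$ uniformly, substitute $y_{x,h}\mapsto x$, and set the other copies of $x$ to zero. Every outcome is a circuit approximating $H_D$.

Let $t=\lfloor D/(2p)\rfloor$, and consider a monomial containing more than $t$ distinct $y$-variables. If it contains two different copies of the same $x$, it always vanishes. Otherwise it survives with probability at most $D^{-(t+1)}<D^{-D/(2p)}$.

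By the union bound, some outcome kills all such monomials in all factors of the circuit. All factors are then $t$-narrow. By Lemma 8 the top fan-in is at least $D^{D/4}\ge D^{D/(2p)}$, a contradiction.

It remains to transfer the bound to IMM. List the variables of each monomial of $\Phi_D$ factor by factor: first $z_{i,a}$, then the $D$ variables $y_{x,h}$ in increasing order of $x\in X_{i,a}$. The valid lists are defined by conditions involving only a position and two consecutive variables.

Form a layered graph whose internal vertices are the pairs (position, variable). Join permitted consecutive pairs, and join the source to the permitted first variables. Label each of these edges by the variable at its head. Join the last layer to the sink by edges of weight 1. This graph exhibits $\Phi_D$ as a projection of $\mathrm{IMM}_{N,d+1}$. ∎

## 5. Width two: proof of Theorem 3

Let $K$ have characteristic 2. Let $R$ be the polynomial ring over $K$ in all the variables, modulo their squares. Let $\mathfrak m$ be its ideal of constant-free elements. Every $g\in R$ satisfies $g^2=g(0)^2$. In particular, elements of $\mathfrak m$ square to zero, and elements of $1+\mathfrak m$ are their own inverses.

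A *term* is the image in $R$ of a product of polynomials of degree at most 2. Scalars are terms, and products of terms are terms.

The derivation $E=x_0\partial_{x_0}$ descends to $R$, where $Eg=g-g|_{x_0=0}$. So $E$ maps a term to a sum of two terms.

**Lemma 9.** Let $f=\mathbf u^TM_1\cdots M_s\mathbf v$ be a width-two program over $K$ in which every $M_i(0)$ is invertible. Then the image of $f\cdot Ef$ in $R$ is a sum of at most $52s^4$ terms.

*Proof.* **Step 1: pass to the normal form of the source paper.** Let $N_i=M_1(0)\cdots M_i(0)$, with $N_0=\mathrm{id}$. Then $N_{i-1}M_iN_i^{-1}=\mathrm{id}+A_i$, where $A_i$ has homogeneous linear entries. With $\mathbf v'=N_s\mathbf v$,
$$f=\mathbf u^T(\mathrm{id}+A_1)\cdots(\mathrm{id}+A_s)\mathbf v'.$$

**Step 2: factor into elementary matrices.** From now on we work in $R$. Write
$$\mathsf U(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
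\mathsf L(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix}.$$
Suppose $\mathrm{id}+A_i=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right)$. Its determinant $\Delta$ has degree at most 2 and lies in $1+\mathfrak m$. Since $\alpha^{-1}=\alpha$,
$$\mathrm{id}+A_i=\mathsf L(\gamma\alpha)\operatorname{diag}(\alpha,\Delta\alpha)\,\mathsf U(\beta\alpha).$$
The arguments of $\mathsf L$ and $\mathsf U$ are terms in $\mathfrak m$. The diagonal entries are terms in $1+\mathfrak m$.

Moving such a diagonal matrix past $\mathsf U$ or $\mathsf L$ multiplies the argument by a ratio of the two diagonal entries. This ratio equals their product, so it is a term. Moving all diagonal matrices to the right gives
$$\prod_i(\mathrm{id}+A_i)=\mathsf L(c_1)\mathsf U(b_1)\cdots\mathsf L(c_s)\mathsf U(b_s)\operatorname{diag}(d_1,d_2),$$
where $b_i,c_i\in\mathfrak m$ and $d_1,d_2$ are all terms.

**Step 3: commutators are scalars.** For $b,c\in\mathfrak m$ we have $b^2=c^2=0$ and $(1+bc)^2=1$. Therefore
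$$\mathsf U(b)\mathsf L(c)=\begin{pmatrix}1+bc&b\\c&1\end{pmatrix}
=(1+bc)\begin{pmatrix}1&b\\c&1+bc\end{pmatrix}
=(1+bc)\,\mathsf L(c)\mathsf U(b).$$
Use this to move every $\mathsf L$ to the left. With $B=\sum_ib_i$ and $C=\sum_ic_i$, we obtain $f=\lambda h$, where
$$\lambda=\prod_{i<j}(1+b_ic_j),\qquad
h=\mathbf u^T\begin{pmatrix}d_1&Bd_2\\Cd_1&(1+BC)d_2\end{pmatrix}\mathbf v'.$$
Here $h$ is a sum of at most $s^2+2s+2\le5s^2$ terms.

**Step 4: remove the scalar factor.** Since $\lambda^2=1$ and $h^2=h(0)^2$,
$$f\,Ef=h(0)^2\,\frac{E\lambda}{\lambda}+h\,Eh
=h(0)^2\sum_{i<j}(1+b_ic_j)E(b_ic_j)+h\,Eh.$$
The first part is a sum of at most $4\binom s2\le2s^2$ terms. The second is a sum of at most $5s^2\cdot10s^2=50s^4$ terms. ∎

*Proof of Theorem 3.* Let $X$ consist of $x_0$ and the $88k$ $x$-variables of $G=G_{k,11,8}$. Let $Z$ consist of its $z$-variables. Polynomials of degree at most 2 are 2-narrow. By (M2) and Lemma 4, every term has measure $\mu_{k,0}$ at most
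$$\binom{88k+1}{\le4k}\le2\binom{88k}{\le4k}\le2(22e)^{4k}.$$
So every program $f$ as in Lemma 9 satisfies
$$\mu_{k,0}(f\,Ef)\le104\,s^4(22e)^{4k}.\tag{3}$$

Inequality (3) also holds without the invertibility assumption. To see this, replace each $M_i$ by $M_i+\tau\,\mathrm{id}$, apply (3) over $K(\tau)$, and set $\tau=0$ using (M3).

Now take $K=\mathbb F((\epsilon))$ and a program of length $s$ approximating $W_k$. Setting $\epsilon=0$ and using (M3) again shows that (3) holds for $f=W_k$.

We have $W_k\,EW_k=x_0G+x_0^2G^2$, whose multilinear part is $x_0G$. As in (1), its measure is $11^{8k}$. Hence
$$104\,s^4\ge\Big(\frac{121}{22e}\Big)^{4k}\ge2^{4k}.$$
Since $104<4^4$, this gives $s\ge2^{k-2}$. ∎

## 6. Sharpness and scope

For fixed $p$, Theorems 1(a), 1(c) and 2 are optimal up to the constant in the exponent. Expanding into monomials gives top fan-in at most $2^N$ in 1(a) and $w^{d-1}$ in 1(c). Expanding each of the $D$ factors of $\Phi_D$ gives a depth-four circuit of size $D^{O(D)}$.

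Positive characteristic is necessary in Theorem 1. Over $\mathbb Q$, Gupta–Kamath–Kayal–Saptharishi (2013) constructed depth-three circuits of size $2^{O(\sqrt n\log n)}$ for the determinant. Theorem 1(b) shows that this "chasm at depth three" fails over every field of positive characteristic, even when the field is algebraically closed and approximation is allowed.

Problem A remains open in characteristic zero, and these results do not separate $\mathsf{VP}$ from $\mathsf{VNP}$.

Finally, Theorem 3 and the theorem of Bringmann–Ikenmeyer–Zuiddam give a complete classification for width two:
$$\overline{\mathsf{VBP}_2}=\overline{\mathsf{VF}}\ \text{ over }\mathbb F
\quad\Longleftrightarrow\quad\operatorname{char}\mathbb F\ne2.$$
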